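\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\N{\mathbb{N}}
\newcommand\F{\mathbb{F}}
\newcommand\G{\mathbf{G}}
\newcommand\B{\mathcal{B}}
\newcommand\eps{\varepsilon}
\newcommand\FOP{\mathrm{FOP}}
\newcommand\VC{\mathrm{VC}}
\newcommand\id{\mathrm{id}}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title[Higher-order stable sets]{The structure of higher-order stable sets in arbitrary finite abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

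\begin{abstract}
Let $G$ be a finite abelian group and let $k\ge 1$. We describe the subsets $A$ of $G$ that omit the functional order property $\FOP_k$, a higher-order form of model-theoretic stability. There is a bounded partition of $G$ into nil-Bohr sets of degree $k-1$, and a local polynomial of degree $k$ on each cell with values in a bounded \emph{finite} group, such that outside a small union of cells, every level set lies almost entirely inside or almost entirely outside $A$. For $k=2$ the local polynomials all come from one quadratic polynomial on $G$. Such a description was available for $k=1$ and, by work of Terry and Wolf, for $k=2$ and $G=\F_p^n$ with $p$ odd. We also prove a strong regularity lemma for sets of bounded $\VC_k$-dimension, again for all $G$ and all $k$.
\end{abstract}

\maketitle

\section{Introduction}

Green's arithmetic regularity lemma \cite{green} describes an arbitrary subset of a finite abelian group in terms of Bohr sets. Like Szemer\'edi's regularity lemma for graphs, it has to allow pieces of intermediate density, exceptional pieces, and tower-type bounds. Malliaris and Shelah \cite{ms} showed that for graphs all three defects disappear under the model-theoretic hypothesis of \emph{stability}. Terry and Wolf \cite{tw1,tw2} found the arithmetic counterpart: for a stable subset of a finite abelian group there is a subgroup of bounded index, \emph{every} coset of which is almost contained in the set or almost disjoint from it. Conant, Pillay and Terry \cite{cpt1} proved this for all finite groups, and Conant \cite{conant} bounded the index polynomially. Under the weaker hypothesis of bounded VC-dimension the intermediate densities still disappear, but one needs Bohr sets and exceptional pieces \cite{afz,sisask,cpt2}.

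These are results of linear Fourier analysis. The higher-order theory was started by Terry and Wolf \cite{tw3}. They introduced a ternary form of stability, the absence of the \emph{functional order property}, and proved that it forces quadratic structure ``up to linear error'' in $\F_p^n$ for odd $p$. Abd Aldaim, Conant and Terry \cite{act} developed the model theory of this notion in every arity. The problem of finding the corresponding structure theorem in other groups, and in higher arity, has to our knowledge remained open. We solve it here for all finite abelian groups and all arities.

Part of our argument has a parallel in the work of Jamneshan, Shalom and Tao \cite{jst} on Conze--Lesigne systems of arbitrary countable abelian groups. They identified a \emph{finite} top structure group as the essential new case that appears beyond $\Z$, and they treated that case by a local linearization argument. We show that higher-order stability forces precisely this case.

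\subsection{Higher-order stability}

Throughout, $[\ell]=\{1,\dots,\ell\}$ and $\T=\R/\Z$.

\begin{definition}[Functional order property and $\VC_k$-dimension]\label{fop-def}
Let $A$ be a subset of an abelian group $G$, and let $k,\ell\ge1$.
\begin{itemize}
\item[(i)] $A$ has $\ell$-$\FOP_k$ if there are $b_{j,i}\in G$ for $j\in[k]$, $i\in[\ell]$, and $a_\sigma\in G$ for each function $\sigma\colon[\ell]^{k-1}\to[\ell]$, such that
$$a_\sigma+b_{1,i_1}+\dots+b_{k,i_k}\in A\iff i_k\le\sigma(i_1,\dots,i_{k-1}).$$
\item[(ii)] We write $\VC_k(A)\ge\ell$ if there are $b_{j,i}$ as above, and $a_S\in G$ for each $S\subset[\ell]^k$, such that
$$a_S+b_{1,i_1}+\dots+b_{k,i_k}\in A\iff (i_1,\dots,i_k)\in S.$$
\end{itemize}
\end{definition}

For $k=1$ these are the usual order property and VC-dimension. Part (i) is the formulation of \cite{act}. A set without $\ell$-$\FOP_k$ has $\VC_k(A)<\ell$, and for $k,\ell\ge2$ a set with $\VC_{k-1}(A)<\ell$ has no $\ell$-$\FOP_k$.

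The known results for $k=2$ may be summarized as follows. A \emph{quadratic factor} is the partition of $\F_p^n$ into the joint level sets, or \emph{atoms}, of some linear forms and some quadratic forms.

\begin{theorem}[The quadratic case in odd characteristic]\label{tw-thm}
Fix an odd prime $p$, an integer $\ell$, and $\eps>0$. Let $A\subset\F_p^n$.
\begin{itemize}
\item[(i)] \cite{tw4,tw5} If $\VC_2(A)<\ell$, then $A$ differs in at most $\eps p^n$ points from a union of atoms of a quadratic factor of bounded complexity. The number of quadratic forms can be taken to be logarithmic in $1/\eps$.
\item[(ii)] \cite{tw3} If $A$ has no $\ell$-$\FOP_2$, there is a quadratic factor of bounded complexity such that, outside a proportion $\eps$ of the atoms of its linear part, the density of $A$ on every atom is within $\eps$ of $0$ or $1$.
\end{itemize}
\end{theorem}

\subsection{Main result}

A general group may have no useful subgroups, so we first need a replacement for the linear part of a factor. A \emph{$d$-cube} in $G$ is a tuple $(x+\omega\cdot h)_{\omega\in\{0,1\}^d}$ with $x\in G$ and $h\in G^d$.

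\begin{definition}[Nil-Bohr partitions and local polynomials]\
\begin{itemize}
\item[(i)] For each $s\ge0$, enumerate the countably many filtered nilmanifolds of degree at most $s$ with connected filtration groups, and fix a Riemannian metric on each (a flat one if $s=1$). A map from $G$ to such a nilmanifold is \emph{polynomial} if it sends cubes to Host--Kra cubes; see \cite{jt}. A \emph{nil-Bohr partition of degree $s$ and complexity at most $m$} is a partition of $G$ generated by at most $m$ sets $g^{-1}(U)$, where each $g$ is a polynomial map into one of the first $m$ nilmanifolds and $U$ is an open ball. Its parts are called \emph{cells}.
\item[(ii)] A map $P$ from $G$ to an abelian group is \emph{locally polynomial of degree at most $k$} on $C\subset G$ if $\sum_\omega(-1)^{|\omega|}P(c_\omega)=0$ for every $(k+1)$-cube $c$ with all vertices in $C$. If $C=G$ we call $P$ a \emph{polynomial}.
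\item[(iii)] A set $C\subset G$ is \emph{$\eta$-homogeneous} for $A$ if $\min(|C\cap A|,|C\setminus A|)\le\eta|C|$.
\end{itemize}
\end{definition}

A nil-Bohr partition of degree $0$ is trivial, and one of degree $1$ is a partition by Bohr sets.

\begin{theorem}[Structure of higher-order stable sets]\label{main-thm}
Let $k,\ell\ge1$, $0<\eps<1$, and $\psi\colon\N\to(0,1)$. There is $M=M(k,\ell,\eps,\psi)$ with the following property. Let $G$ be a finite abelian group and let $A\subset G$ have no $\ell$-$\FOP_k$. Then for some $m\le M$ there exist
\begin{itemize}
\item a nil-Bohr partition $\B$ of degree $k-1$ and complexity at most $m$,
\item an abelian group $K$ with $|K|\le m$, and a map $P\colon G\to K$ that is locally polynomial of degree at most $k$ on every cell of $\B$,
\item a union $E$ of cells of $\B$ with $|E|\le\eps|G|$,
\end{itemize}
such that for every cell $C$ outside $E$ and \emph{every} $a\in K$, the atom $C_a=\{x\in C:P(x)=a\}$ is $\psi(m)$-homogeneous for $A$ and satisfies
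$$\left||C_a|-\frac{|C|}{|K|}\right|\le\psi(m)\frac{|C|}{|K|}.$$
If $k=2$, one can also require that $P-Q$ is constant on each cell, where $Q\colon G\to K'$ is a polynomial of degree at most $2$ and $K'\supset K$ is an abelian group with $|K'|\le|K|^2$.
\end{theorem}

Thus the exceptional set has lower degree than the structure, and the error inside the remaining atoms is as small as we like compared with the total complexity. For $k=1$ we recover the stable arithmetic regularity lemma.

The case $k=2$ has a consequence that cannot be seen in $\F_p^n$. If $|G|$ has no prime factor up to $M^2$, then $Q$ is constant, so the non-empty atoms are just the cells. In particular, \emph{a subset of $\Z/p\Z$ without $\ell$-$\FOP_2$ is approximately a union of cells of a bounded Bohr partition}; no quadratic structure occurs.

If a global approximation is enough, the part of degree $k$ has polynomial size.

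\begin{theorem}[Polynomial bound in the top degree]\label{poly-thm}
For each $\ell$ there is a constant $C_\ell$ such that the following holds for all $k\ge1$ and $0<\eps<1$. If $G$ is a finite abelian group and $A\subset G$ has no $\ell$-$\FOP_k$, then there are a nil-Bohr partition of degree $k-1$ and complexity $O_{k,\ell,\eps}(1)$, an abelian group $K$ with $|K|\le(2/\eps)^{C_\ell}$, and a map $P\colon G\to K$ locally polynomial of degree at most $k$ on every cell, such that $A$ differs in at most $\eps|G|$ points from a union of atoms $C_a$.
\end{theorem}

The same method extends Theorem \ref{tw-thm}(i).

\begin{theorem}[Sets of bounded $\VC_k$-dimension]\label{vc-thm}
Let $k,D\ge1$, $0<\eps<1$, and $\psi\colon\N\to(0,1)$. Let $G$ be a finite abelian group and let $A\subset G$ have $\VC_k(A)\le D$.
\begin{itemize}
\item[(i)] For some $m=O_{k,D,\eps,\psi}(1)$ there is a nil-Bohr partition of degree $k$ and complexity at most $m$ such that the cells which are not $\psi(m)$-homogeneous for $A$ contain at most $\eps|G|$ points in total.
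\item[(ii)] Suppose $NG=0$. Then $A$ differs in at most $\eps|G|$ points from a union of joint level sets of $O(D\log(2/\eps))$ polynomials $G\to\T$ of degree at most $k$ and $O_{k,D,\eps,N}(1)$ polynomials $G\to\T$ of degree at most $k-1$. The first implied constant is absolute.
\end{itemize}
\end{theorem}

\begin{remark}
The proofs use ultraproducts, and they give no value for $M$ or for the complexity of the nil-Bohr partitions. For $k\ge3$ we do not prove that the local polynomials in Theorem \ref{main-thm} come from a polynomial on all of $G$.
\end{remark}

\subsection{Overview of proof}

We pass to an ultraproduct and use the structure theory of Candela and Szegedy \cite{cs1,cs2} to model $1_A$ by a function $F$ on a compact $k$-step nilspace $X$. Let $Z$ be the top structure group of $X$. The main step, Proposition \ref{lift}, lifts every \emph{binary} pattern that occurs with positive probability in the kernel $F(x+t)$, $x\in X$, $t\in Z$, to a $(k+1)$-ary pattern in $A$. So higher-order stability of $A$ becomes ordinary stability for the action of $Z$. It follows that $F$ is the indicator of a set that is invariant under an open subgroup of $Z$, and we may take $Z$ to be finite. A separate argument shows that the boundary of this set is null, which is what allows an arbitrary function $\psi$. This occupies Section \ref{finite-sec}.

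In Section \ref{lin-sec} we treat a finite structure group; for $k=2$ we use a local linearization in the spirit of \cite[\S3]{jst}. Derivatives of the extension in small directions are exactly additive; a local homomorphism with finitely many values vanishes near the identity; and finitely many translates of a neighborhood cover everything. Bohr neighborhoods take the place of neighborhoods in the Kronecker factor, and Bogolyubov's lemma that of the Steinhaus lemma. Section \ref{conc-sec} returns to finite groups, and Section \ref{ex-sec} gives examples.

Several ingredients are adapted from earlier work. The fact that $F$ is $\{0,1\}$-valued is the arithmetic counterpart of the hypergraph regularity theorem of Chernikov and Towsner \cite{ct}. The splitting argument in Proposition \ref{stab} is that of \cite{ms}, and its use of stabilizers follows \cite{afz,sisask,conant}. The nullity of the boundary is a higher-order form of the compact domination used in \cite{cpt2}; related statements in topological dynamics are proved in \cite{fgjo,qy}.

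\section{Notation}\label{not-sec}

\subsection{Nilspaces}

We refer to \cite{can1,can2} for nilspace theory. All compact nilspaces are metrizable. A compact $k$-step nilspace $X$ has closed cube sets $C^d(X)\subset X^{\{0,1\}^d}$, and the last vertex of a $(k+1)$-cube is a continuous function of the others. We use the following facts from \cite[Chapter 3]{can1} and \cite[Chapter 2]{can2}.

\begin{itemize}
\item[(N1)] The \emph{top structure group} $Z$ is a compact abelian group acting freely and continuously on $X$, and $X/Z$ is a compact $(k-1)$-step nilspace. If $c\in C^d(X)$ and $t\in Z^{\{0,1\}^d}$, then $c+t$ is a cube if and only if $t_\omega$ is a polynomial in $\omega$ of degree at most $k$. For $d=k+1$ this says that $\sum_\omega(-1)^{|\omega|}t_\omega=0$.
\item[(N2)] $C^d(X)$ has a Haar probability measure $\mu^{[d]}$, invariant under the translations in (N1). The measure $\mu=\mu^{[0]}$ on $X$ has full support. Any two distinct vertices of a random cube are independent with law $\mu$. The conditional law of the cube, given that a specified vertex equals $y$, can be chosen weakly continuous in $y\in X$.
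\item[(N3)] For a closed subgroup $Z'\le Z$, the quotient $X/Z'$ is a compact $k$-step nilspace with top structure group $Z/Z'$, and the quotient map preserves the measures $\mu^{[d]}$.
\item[(N4)] $X$ is an inverse limit of $k$-step nilspaces $X_j$ of \emph{finite rank}, meaning that their structure groups are Lie groups. The maps $p_j\colon X\to X_j$ are continuous morphisms, equivariant with respect to surjective homomorphisms of the top structure groups.
\end{itemize}

A compact $1$-step nilspace is a torsor of a compact abelian group, and morphisms from an abelian group into it are affine. The next result is used only to pass from nilspaces to nilmanifolds.

\begin{theorem}[Toral embedding {\cite[Theorem 1.1]{cgs}}]\label{embed}
Every compact $s$-step nilspace of finite rank has a continuous injective morphism into a filtered nilmanifold of degree at most $s$ with connected filtration groups.
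\end{theorem}

\subsection{Ultraproducts}

Let $\G$ be the ultraproduct of finite abelian groups $G_n$ along a non-principal ultrafilter. Internal sets and maps are ultraproducts of sets and maps. The word ``finite'' always has its standard meaning. Expectations over powers of $\G$ are with respect to Loeb measure. A bounded Loeb measurable function agrees almost everywhere with the standard part of a bounded internal function, so the Gowers seminorms $\|\cdot\|_{U^d}$ and the usual Cauchy--Schwarz inequalities extend to such functions.

\begin{definition}\label{factor-def}
A \emph{nilspace factor of order $k$} of $\G$ is a compact $k$-step nilspace $X$ with a measurable map $\gamma\colon\G\to X$ such that
\begin{itemize}
\item[(i)] for each $d$, the image under $\gamma$ of a random $d$-cube of $\G$ has law $\mu^{[d]}$;
\item[(ii)] for each continuous morphism $p$ from $X$ to a finite rank nilspace $X'$, there are morphisms $\phi_n\colon G_n\to X'$ whose ultralimit equals $p\circ\gamma$ almost everywhere.
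\end{itemize}
\end{definition}

By (N3), a quotient $X/Z'$ of a nilspace factor is again a nilspace factor.

\begin{theorem}[Candela--Szegedy]\label{cs-thm}
Given $k\ge1$ and countably many bounded measurable functions $f_j$ on $\G$, there is a nilspace factor $(X,\gamma)$ of order $k$ with $\|f_j-\E(f_j|\gamma)\|_{U^{k+1}}=0$ for all $j$.
\end{theorem}

This is the form in which the regularity theorem of \cite{cs2} is proved in \S\S3--5 of that paper. The $f_j$ are placed in a separable cubic coupling, \cite[Theorem 4.2]{cs1} gives the factor with property (i), and the stability theorem for morphisms in \cite[\S4]{cs2} gives (ii).

\section{Finiteness of the top structure group}\label{finite-sec}

In this section $A\subset\G$ is internal and $(X,\gamma)$ is a nilspace factor of order $k$. We assume that $F\colon X\to[0,1]$ is a Borel function with
\begin{equation}\label{null}
\|1_A-F\circ\gamma\|_{U^{k+1}}=0.
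\end{equation}
Write $F_1=F$ and $F_0=1-F$. We denote the Haar probability measure on the top structure group $Z$ by $dt$ or $|\cdot|$.

\subsection{Lifting patterns}

The \emph{density} of a matrix $\Pi\in\{0,1\}^{m\times n}$ is
$$\delta(\Pi)=\int_{X^m}\int_{Z^n}\prod_{i=1}^m\prod_{j=1}^nF_{\Pi(i,j)}(x_i+t_j)\,dt\,d\mu^m(x).$$

\begin{proposition}[Binary patterns lift]\label{lift}
If $\delta(\Pi)>0$, there are $b_{j,i}\in\G$ for $j\in[k]$, $i\in[m]$, and $a_\sigma\in\G$ for $\sigma\colon[m]^{k-1}\to[n]$, such that
\begin{equation}\label{pattern}
a_\sigma+b_{1,i_1}+\dots+b_{k,i_k}\in A\iff\Pi\big(i_k,\sigma(i_1,\dots,i_{k-1})\big)=1.
\end{equation}
\end{proposition}

\begin{proof}
Choose all the $a_\sigma$ and $b_{j,i}$ uniformly and independently. For $u\in[m]^{k-1}$ and $i\in[m]$ put
$$y(\sigma,u,i)=a_\sigma+b_{1,u_1}+\dots+b_{k-1,u_{k-1}}+b_{k,i}.$$
Each of these forms involves $k+1$ variables, and every other form omits at least one of them. So after freezing the remaining variables, $k+1$ applications of Cauchy--Schwarz bound an average of a product of $1$-bounded functions of these forms by the $U^{k+1}$ seminorm of any one of the functions. By \eqref{null}, the probability of \eqref{pattern} therefore equals
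\begin{equation}\label{prob}
\E\prod_{\sigma,u,i}F_{\Pi(i,\sigma(u))}\big(\gamma(y(\sigma,u,i))\big).
\end{equation}

We realize the $y(\sigma,u,i)$ as vertices of one random cube $(x+\omega\cdot h)_\omega$. Take one direction for each $\sigma$ and one for each pair $(j,i)$, and set $a_\sigma=x+h_\sigma$ and $b_{j,i}=h_{j,i}$. For any elements $t_{\sigma,u}\in Z$, the map
$$\omega\mapsto\sum_{\sigma,u}\omega_\sigma\,\omega_{1,u_1}\cdots\omega_{k-1,u_{k-1}}\,t_{\sigma,u}$$
has degree at most $k$, and its value at the vertex corresponding to $y(\sigma,u,i)$ is $t_{\sigma,u}$. By Definition \ref{factor-def}(i) and (N2), adding $t_{\sigma,u}$ to each $\gamma(y(\sigma,u,i))$ does not change \eqref{prob}.

Now average over independent uniform $t_{\sigma,u}$. Put
$$W_j(x_1,\dots,x_m)=\int_Z\prod_{i=1}^mF_{\Pi(i,j)}(x_i+t)\,dt,\qquad W=\prod_{j=1}^nW_j.$$
Then $0\le W\le W_j$ and $\int W\,d\mu^m=\delta(\Pi)$, and \eqref{prob} is at least
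$$\E\prod_{\sigma,u}w(a_\sigma+b_{1,u_1}+\dots+b_{k-1,u_{k-1}}),\qquad w(x)=W\big(\gamma(x+b_{k,1}),\dots,\gamma(x+b_{k,m})\big).$$
Let $R$ be the number of pairs $(\sigma,u)$. For fixed $b_{k,1},\dots,b_{k,m}$, this is the density of a complete $k$-partite hypergraph with $R$ edges in a non-negative kernel. Applying Jensen's inequality once for each part bounds it below by $(\E_xw(x))^R$. The points $x+b_{k,i}$ are independent and uniform, so one more application of Jensen's inequality gives the lower bound $\delta(\Pi)^R>0$.
\end{proof}

We apply this to two matrices. If $A$ has no $\ell$-$\FOP_k$, then the $\ell\times\ell$ \emph{ladder} $\Pi(i,j)=1_{i\le j}$ has density zero. If $\VC_k(A)\le D$, then the \emph{shattering matrix}, which has $D+1$ rows and all possible columns, has density zero. Indeed, for that matrix the right-hand side of \eqref{pattern} defines every subset of $[D+1]^k$ as $\sigma$ varies.

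\subsection{The boundary}

For a Borel set $B\subset X$, let $O_1$ be the largest open set in which $B$ has full measure, and $O_0$ the largest open set in which $B$ is null. These sets are disjoint. The closed set $\partial B=X\setminus(O_0\cup O_1)$ is the \emph{essential boundary} of $B$.

\begin{proposition}[Null boundary]\label{boundary}
If $\VC_k(A)$ is finite, then $F=1_B$ almost everywhere for a Borel set $B$. Moreover $A=\gamma^{-1}(B)$ up to a null set, and $\mu(\partial B)=0$.
\end{proposition}

\begin{proof}
Suppose that $S=\{0<F<1\}$ has positive measure. By Jensen's inequality, the set of $(x,t)\in X^m\times Z^n$ with all $x_i+t_j\in S$ has measure at least $\mu(S)^{mn}$. Then every matrix has positive density, which is false. So $F=1_B$. By \eqref{null} and the Gowers--Cauchy--Schwarz inequality, $1_A-F\circ\gamma$ is orthogonal to every bounded function of $\gamma$ (see Lemma \ref{orth} below). Hence $F\circ\gamma=\E(1_A|\gamma)$, and since this is $\{0,1\}$-valued it equals $1_A$.

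Fix $d\ge1$ and a vertex $\omega_0\in\{0,1\}^d$, and let $\mu_y$ be the continuous family of conditional laws of a $d$-cube given $c_{\omega_0}=y$. Under $\mu_y$ every other vertex has law $\mu$. This holds for almost every $y$ by (N2), and then for every $y$ by continuity and full support. It follows that for Borel sets $S_\omega$ the function
$$\Phi(y)=\int\prod_{\omega\ne\omega_0}1_{S_\omega}(c_\omega)\,d\mu_y(c)$$
is continuous: if we approximate each $1_{S_\omega}$ in $L^1(\mu)$ by continuous functions with values in $[0,1]$, the resulting integrals converge to $\Phi$ uniformly.

Suppose that $\int_{\partial B}\Phi\,d\mu>0$. Then $\Phi$ is positive on a neighborhood of some point of $\partial B$, and this neighborhood meets both $B$ and $X\setminus B$ in positive measure. So $\int_B\Phi\,d\mu$ and $\int_{X\setminus B}\Phi\,d\mu$ are both positive.

If $\mu(\partial B)>0$, then by the monotonicity of the Gowers seminorms a random $d$-cube has all its vertices in $\partial B$ with positive probability. By the previous paragraph we can replace $\partial B$ by either $B$ or its complement, one vertex at a time, and keep the probability positive. So for every $d$, every pattern of membership in $A$ occurs on some $d$-cube of $\G$. The points in Definition \ref{fop-def}(ii) are distinct vertices of a cube, as in the proof of Proposition \ref{lift}. Thus $\VC_k(A)$ is infinite, a contradiction.
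\end{proof}

We used the following standard fact, which will be needed again.

\begin{lemma}\label{orth}
Let $(Y,\gamma)$ be a nilspace factor of order $s$. If $w$ is bounded and $\|w\|_{U^{s+1}}=0$, then $\E\,w\cdot(f\circ\gamma)=0$ for every bounded Borel function $f$ on $Y$.
\end{lemma}

\begin{proof}
On $C^{s+1}(Y)$ the function $f(c_0)$ is a Borel function of the other vertices. It is therefore an $L^1(\mu^{[s+1]})$-limit of finite sums of products $\prod_{\omega\ne0}f_\omega(c_\omega)$ with $f_\omega$ bounded. For each such product, the average of $w(c_0)\prod_{\omega\neq0}f_\omega(\gamma(c_\omega))$ over the $(s+1)$-cubes $c$ of $\G$ vanishes by the Gowers--Cauchy--Schwarz inequality.
\end{proof}

\subsection{Stabilizers}

Let $B$ be as in Proposition \ref{boundary}, and define
$$\rho(t)=\mu\big(B\,\triangle\,(B+t)\big),\qquad t\in Z.$$
This function is continuous, symmetric and subadditive.

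\begin{proposition}[The stable case]\label{stab}
Suppose that $A$ has no $\ell$-$\FOP_k$.
\begin{itemize}
\item[(i)] $\rho$ vanishes on an open subgroup of $Z$.
\item[(ii)] For $0<\eps<1$, there is an open subgroup of index at most $(2/\eps)^{O_\ell(1)}$ on which $\rho\le\eps$.
\end{itemize}
\end{proposition}

\begin{proof}
A \emph{tree of height $J$} consists of points $x_v\in X$ for $v\in\{0,1\}^{<J}$ and $t_w\in Z$ for $w\in\{0,1\}^J$, such that whenever $v$ is a proper initial segment of $w$, we have $x_v+t_w\in B$ exactly when the digit of $w$ following $v$ is $1$. By Hodges' lemma \cite[Lemma 6.7.9]{hodges}, there is $J=J(\ell)$ such that in any tree of height $J$, some $\ell$ nodes and $\ell$ leaves form a ladder. Ladders have density zero, so the trees of height $J$ form a null set.

Let $\eta_0,\dots,\eta_{J-1}\ge0$, and put $\tau_i=\eta_0\cdots\eta_{i-1}$, with $\tau_0=1$. We claim that there are $i<J$ and a Borel set $T\subset Z$, with $|T|>0$ and $|T|\ge\tau_i$, such that
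\begin{equation}\label{good}
\min\big(|\{t\in T:x+t\in B\}|,\ |\{t\in T:x+t\notin B\}|\big)\le\eta_i|T|
\end{equation}
for almost every $x$. If not, start from $T_\emptyset=Z$. Given $T_v$ with $v$ of length $i<J$, with $|T_v|>0$ and $|T_v|\ge\tau_i$, there is a positive measure set of points $x_v$ that violate \eqref{good}. Each of them splits $T_v$ into sets $T_{v0}$ and $T_{v1}$ of measure greater than $\eta_i|T_v|$. At the last level choose any $t_w\in T_w$. By Fubini's theorem this produces a positive measure set of trees, which proves the claim.

By \eqref{good}, the average of $\rho(t-t')$ over $t,t'\in T$ is at most $2\eta_i$. By Markov's inequality, the closed symmetric set $S=\{\rho\le4\eta_i\}$ has $|S|\ge|T|/2$. Taking all $\eta_i=0$, we see that the subgroup $\{\rho=0\}$ has positive measure, so it is open. This is (i).

For (ii), take $\eta_i=\eps\tau_i/24$, so that $\tau_i=(\eps/24)^{2^i-1}$. The subgroup $Z'$ generated by $S$ is open, of index at most $2/\tau_i$. If $z_j$ has word length exactly $j$ with respect to $S$, then the sets $z_0+S,z_3+S,z_6+S,\dots$ are disjoint. So every element of $Z'$ is a sum of at most $3/|S|\le6/\tau_i$ elements of $S$, and $\rho\le24\eta_i/\tau_i=\eps$ on $Z'$.
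\end{proof}

For $\chi\in\hat Z$, let $B_\chi$ be the orthogonal projection of $1_B$ onto the space of $f\in L^2(X)$ with $f(x+t)=e(\chi(t))f(x)$, where $e(\theta)=e^{2\pi i\theta}$.

\begin{proposition}[The case of bounded dimension]\label{chang}
Suppose that $\VC_k(A)\le D$, where $D\geq 1$, and let $0<\delta<1$. There is a subgroup $\Gamma\le\hat Z$, generated by $O(D\log(2/\delta))$ elements, with $\sum_{\chi\notin\Gamma}\|B_\chi\|_2^2\le\delta$.
\end{proposition}

\begin{proof}
Let $S=\{\rho\le\delta\}$, $u=\lceil16/\delta^2\rceil$, and $m=Du$. Given $x_1,\dots,x_m\in X$, consider the subsets of $[m]$ that equal $\{i:x_i+t\in B\}$ for a positive measure set of $t$. The shattering matrix has density zero, so for almost every $(x_i)$ this family shatters no set of size $D+1$. By the Sauer--Shelah lemma it has at most $(eu)^D$ members. Computing the probability that independent $t,t'$ give the same subset, we get
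$$(eu)^{-D}\le\int_{Z^2}(1-\rho(t-t'))^m\,dt\,dt'\le|S|+e^{-\delta m}.$$
Since $e^{\delta u}\ge(\delta u)^2/2\ge2eu$, it follows that $|S|\ge\frac12(eu)^{-D}$.

By Chang's lemma \cite{chang}, the characters with $|\E_{t\in S}e(\chi(t))|\ge1/2$ lie in a subgroup $\Gamma$ generated by $O(\log(2/|S|))$ elements. For $\chi\notin\Gamma$ we have $\E_{t\in S}|e(\chi(t))-1|^2\ge1$. Now average the identity $\rho(t)=\sum_\chi|e(\chi(t))-1|^2\|B_\chi\|_2^2$ over $t\in S$.
\end{proof}

\section{Linearization over a finite structure group}\label{lin-sec}

\subsection{Local polynomials}

Let $X'$ be a compact $k$-step nilspace with finite top structure group $K$, and let $q\colon X'\to Y=X'/K$ be the projection. Give $X'$ a $K$-invariant metric and $Y$ the quotient metric. Choose $\delta_0>0$ with $\dist(x,x+a)\ge4\delta_0$ for all $x$ and all $a\ne0$.

If $\dist(qx,qx')<\delta_0$, there is a unique $a\in K$ with $\dist(x',x+a)<\delta_0$; we denote it by $[x',x]$. It is locally constant, it satisfies $[x'+a,x]=[x',x]+a$, and
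\begin{equation}\label{add}
[x'',x]=[x'',x']+[x',x]
\end{equation}
whenever the three projections are pairwise within $\delta_0$. For a $k$-cube $c$ whose projection has diameter less than $\delta_0$, put
$$\partial c=\sum_\omega(-1)^{|\omega|}[c_\omega,c_0].$$
By \eqref{add}, the base point $c_0$ may be replaced by any point whose projection is within $\delta_0$ of every $qc_\omega$.

\begin{lemma}[Rigidity of the top derivative]\label{rigid}
There is $0<\delta_1\le\delta_0$ such that if $c,c'$ are opposite faces of a $(k+1)$-cube, and each has a projection of diameter less than $\delta_1$, then $\partial c=\partial c'$.
\end{lemma}

\begin{proof}
Otherwise there are cubes $(c^n,c'^n)$ with $\partial c^n\ne\partial c'^n$ and with both diameters tending to $0$. Along a subsequence they converge to a cube $(c,c')$ with $c_\omega=c_0+a_\omega$ and $c'_\omega=c'_0+a'_\omega$ for some $a_\omega,a'_\omega\in K$. For large $n$ we have $[c^n_\omega,c^n_0]=a_\omega$ and $[c'^n_\omega,c'^n_0]=a'_\omega$. The configuration equal to $c_0$ on one face and to $c'_0$ on the other is also a cube. By (N1), the alternating sums of $a_\omega$ and of $a'_\omega$ are equal, a contradiction.
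\end{proof}

\begin{proposition}[Discretization]\label{disc}
Let $(X,\gamma)$ be a nilspace factor of order $k$, with a fixed metric, and let $\delta>0$.
\begin{itemize}
\item[(i)] There is a finite Borel partition of $X$ into sets of diameter less than $\delta$ whose preimages under $\gamma$ agree, up to null sets, with the cells of an internal nil-Bohr partition of degree $k$.
\item[(ii)] Suppose that the top structure group $K$ of $X$ is finite. Then there are an internal nil-Bohr partition $\B$ of degree $k-1$, an internal map $P\colon\G\to K$ that is locally polynomial of degree at most $k$ on every cell, and a partition of $X$ into Borel sets $S_C+a$ \textup{(}$C\in\B$, $a\in K$\textup{)} of diameter less than $\delta$, such that $C_a=\gamma^{-1}(S_C+a)$ up to null sets.
\end{itemize}
Both nil-Bohr partitions have finite complexity, and we allow their cells to be empty.
\end{proposition}

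\begin{proof}
We prove (ii). By (N4) and compactness, we can choose $X'=X_j$ and $\delta'>0$ such that subsets of $X'$ of diameter less than $\delta'$ pull back to sets of diameter less than $\delta$. The group $K$ is finite and acts freely, so for large $j$ it is also the top structure group of $X'$. Let $\phi=(\phi_n)$ be the internal morphism to $X'$ given by Definition \ref{factor-def}(ii).

Embed $Y=X'/K$ in a nilmanifold of degree at most $k-1$ by Theorem \ref{embed}. Cover $Y$ by finitely many open balls of the nilmanifold, whose boundaries are null for the law of $qp_j\gamma$, and whose intersections with $Y$ have diameter less than $\min(\delta_1,\delta')/2$. They generate a partition of $Y$, and pulling it back by $q\phi$ gives $\B$.

Let $U$ be a part of $Y$, with corresponding cell $C$, and choose $x_C\in q^{-1}(U)$. Define $P(x)=[\phi(x),x_C]$ on $C$. By Lemma \ref{rigid}, $P$ is locally polynomial of degree at most $k$ on $C$. The sets
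$$\{x\in q^{-1}(U):[x,x_C]=a\},\qquad a\in K,$$
are the translates of one another by $K$, and they have diameter less than $\delta'$. Their boundaries lie over the boundary of $U$ and so are null. Hence their preimages under $\phi$ and under $p_j\gamma$ agree up to null sets, and we let $S_C+a$ be their preimages in $X$.

For (i), embed $X'$ itself and cover it by small balls with null boundaries.
\end{proof}

\subsection{From local to global in degree two}

A \emph{Bohr neighborhood} in $\G$ is a set of the form $\{x:\|\xi_i(x)\|<r,\ i\in[n]\}$, where $\xi_1,\dots,\xi_n$ are finitely many internal characters and $r>0$ is standard. These sets are the basic neighborhoods of $0$ for a totally bounded group topology. A \emph{local homomorphism} on a Bohr neighborhood $V$ is a map $\lambda$ with $\lambda(h+h')=\lambda(h)+\lambda(h')$ whenever $h,h',h+h'\in V$.

\begin{lemma}[Finite-valued local homomorphisms]\label{stein}
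An internal local homomorphism with finite image vanishes on some Bohr neighborhood.
\end{lemma}

\begin{proof}
Take a Bohr neighborhood $V'$ whose fourfold sumset lies in the domain. The map is constant on an internal set $S\subset V'$ of positive measure, so it vanishes on $S+S-S-S$. This set contains a Bohr neighborhood by Bogolyubov's lemma \cite[\S4.6]{tv}.
\end{proof}

\begin{lemma}[Extension of bilinear forms]\label{bilinear}
Let $K$ be a finite abelian group, and let $b\colon V\times V\to K$ be internal, symmetric, and a local homomorphism in each variable. Then $b$ agrees on $V'\times V'$, for some Bohr neighborhood $V'$, with an internal symmetric bilinear form $\beta\colon\G\times\G\to K$.
\end{lemma}

\begin{proof}
Let $N=|K|$. Let $W$ be the internal abelian group with generators $\langle v\rangle$ for $v\in V$, and relations $N\langle v\rangle=0$ and $\langle v+v'\rangle=\langle v\rangle+\langle v'\rangle$ for $v,v',v+v'\in V$. Extending in one variable at a time, we can view $b$ as a symmetric bilinear form on $W$. Let $\pi\colon W\to\G/N\G$ send $\langle v\rangle$ to the class $\bar v$ of $v$. We will show that $\pi$ can be inverted near the identity.

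Choose a Bohr neighborhood $V_1$ with $V_1+V_1\subset V$, and a finite set $I\subset V_1+V_1$ with $V_1+V_1\subset I+V_1$. The elements $\langle v\rangle$ with $v\in I$ generate a finite group $W_0$. The internal set $W_1=\{\langle v\rangle:v\in V_1\}+W_0$ is closed under addition, so it is a subgroup. Finitely many translates of $V_1$ cover $\G$, so $\pi(W_1)$ has finite index.

The kernel of $\pi$ on $W_1$ is finite. To see this, it is enough to show that $\langle v\rangle$ takes finitely many values as $v$ ranges over $V_1\cap(y+N\G)$, for any fixed $y$. Choose a Bohr neighborhood $V_2$ whose $N$-fold sumset lies in $V$. If $v=y+Nx$ and $v'=y+Nx'$ lie in $V_1$ and $x-x'\in V_2$, then $\langle v\rangle-\langle v'\rangle=N\langle x-x'\rangle=0$. The claim follows from total boundedness.

Write $\G/N\G$ as an internal direct sum of cyclic groups with generators $e_i$ of orders $n_i\mid N$. Sort the indices into finitely many classes according to $n_i$ and the coset $e_i+\pi(W_1)$, and fix a representative in each class. For an index $i$ with representative $i_0$, choose internally $w_i\in W_1$ with $\pi(w_i)=e_i-e_{i_0}$. Then $n_iw_i$ lies in the finite kernel above. Refine the classes according to the value of $n_iw_i$, and let $i_1$ be a representative of the refined class of $i$. Since $n_i(w_i-w_{i_1})=0$, the rule $s(e_i)=w_i-w_{i_1}$ defines an internal homomorphism $s\colon\G/N\G\to W_1$, and $\pi s(e_i)=e_i-e_{i_1}$.

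So $\pi s-\id$ has finite image. Since $\pi(s\pi-\id)=(\pi s-\id)\pi$ and $\pi$ has finite kernel on $W_1$, the map $s\pi-\id$ has finite image on $W_1$. By Lemma \ref{stein}, $s(\bar v)=\langle v\rangle$ for all $v$ in some Bohr neighborhood. Take $\beta(x,y)=b(s\bar x,s\bar y)$.
\end{proof}

\begin{proposition}[Global quadratic polynomials]\label{quad}
Let $k=2$, and let $\B,P$ be as constructed in Proposition \ref{disc}(ii). There are a group $K'\supset K$ with $|K'|\le|K|^2$, an internal polynomial $Q\colon\G\to K'$ of degree at most $2$, and a refinement of $\B$ to an internal nil-Bohr partition of degree $1$ and finite complexity, such that on each new cell $P-Q$ is constant and the level sets of $P$ for the different $a\in K$ have equal measure.
\end{proposition}

\begin{proof}
The map $q\phi$ is affine, with values in a torsor of a compact abelian Lie group. So there is a Bohr neighborhood $V$ with $\dist(q\phi(x+h),q\phi(x))<\delta_1/10$ for all $x\in\G$ and $h\in V$. For $h,h'\in V$ put
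$$b(h,h')=\partial\big(\phi(x),\phi(x+h),\phi(x+h'),\phi(x+h+h')\big).$$
Any two choices of $x$ give opposite faces of a $3$-cube, so by Lemma \ref{rigid} this does not depend on $x$. It is symmetric. Computing with a common base point shows that it is a local homomorphism in each variable. Let $\beta$ and $V'\subset V$ be given by Lemma \ref{bilinear}.

Write $K=\prod_j\frac1{N_j}\Z/\Z$ with $N_j\ge2$. The $j$-th component $\beta_j$ of $\beta$ is a symmetric $2$-cocycle on $\G/N_j\G$. Since $\T$ is divisible, there is an internal $\T$-valued $Q_j$ on this group with
$$Q_j(x+y)-Q_j(x)-Q_j(y)=\beta_j(x,y).$$
From $0=Q_j(N_jx)=N_jQ_j(x)+\binom{N_j}2\beta_j(x,x)$ we get $2N_jQ_j=0$. Thus $Q=(Q_j)$ is a polynomial of degree at most $2$ with values in $K'=\prod_j\frac1{2N_j}\Z/\Z$, and $|K'|\le|K|^2$.

Fix a cell $C$. The function $R(x)=[\phi(x),x_C]-Q(x)$ is defined on $C+V+V$ and equals $P-Q$ on $C$. Since $b=\beta$ on $V'\times V'$,
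\begin{equation}\label{second}
R(x+h+h')-R(x+h)=R(x+h')-R(x)\qquad(x\in C,\ h,h'\in V').
\end{equation}
Cover $C$ by finitely many sets $x_i+V'$ with $x_i\in C$. By \eqref{second}, each map $h\mapsto R(x_i+h)-R(x_i)$ is a local homomorphism on $V'$ with values in $K'$. By Lemma \ref{stein}, all these maps, for all cells, vanish on one Bohr neighborhood $V''\subset V'$. Using \eqref{second} again, we get $R(x+h')=R(x)$ for all $x\in C$ and $h'\in V''$.

Refine $\B$ by the preimages of finitely many short arcs covering $\T$, under each of the characters that define $V''$. Choose the arcs so that the preimages of their endpoints are null. Two points of a new cell differ by an element of $V''$, so $P-Q$ is constant there.

Finally, let $\chi\in\hat K$ be non-zero and let $C$ be an old cell. Almost everywhere $1_Ce(\chi(P))=f\circ\gamma$, where $f(x+a)=e(\chi(a))f(x)$. By (N1) and (N2), $\mu^{[2]}$ is invariant under adding $a\in K$ at a single vertex, so $\|f\circ\gamma\|_{U^2}=0$. Hence $1_Ce(\chi(P))$ is orthogonal to all internal characters, and by approximation to the indicator of every set defined by our arcs. Fourier inversion on $K$ gives the equidistribution.
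\end{proof}

\section{Conclusion of the argument}\label{conc-sec}

Each theorem is proved by contradiction. If it fails for some fixed parameters, choose a counterexample $A_n\subset G_n$ for which the unspecified complexity bound $n$ does not suffice, and form the ultraproduct $A\subset\G$. The hypothesis on $\FOP_k$ or $\VC_k$ passes to $A$ by \L o\'s's theorem. It is enough to construct internal objects of finite complexity that satisfy the required inequalities with room to spare, since these transfer back to $G_n$ for arbitrarily large $n$.

In each case we apply Theorem \ref{cs-thm} to $1_A$. By Proposition \ref{boundary}, $A=\gamma^{-1}(B)$ up to a null set, where $\mu(\partial B)=0$.

\subsection{Stable sets}

\begin{proof}[Proof of Theorem \ref{main-thm}]
By Proposition \ref{stab}(i), $B$ is invariant up to null sets under an open subgroup $Z'\le Z$. After replacing $X$ by $X/Z'$, we may assume that the top structure group is a finite group $K$. Proposition \ref{boundary} applies to the new factor as well.

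The set $\partial B+K$ is closed and null. Choose a $K$-invariant compact set $L$, disjoint from it, with $\mu(L)>1-\eps/2$. The sets $L\cap O_0$ and $L\cap O_1$ are compact. So there is $\delta>0$ such that any set of diameter less than $\delta$ that meets $L$ is contained in $O_0$ or in $O_1$.

Apply Proposition \ref{disc}(ii) with this $\delta$, and call a cell $C$ \emph{good} if $S_C$ meets $L$. The other cells have total measure less than $\eps/2$. If $C$ is good, then every $S_C+a$ meets $L$. Hence every atom $C_a$ is contained in $A$ or disjoint from $A$, up to a null set. The atoms of a cell all have the same measure.

If $k=2$, refine the partition by Proposition \ref{quad}, and call a new cell good if it lies in a good cell. The properties just stated are preserved.

Let $m$ be an integer that bounds both $|K|$ and the complexity of the partition. Let $E$ be the union of the cells that are null or not good. Every remaining atom has positive measure, and for it both error terms in the theorem are infinitesimal. They are therefore smaller than the stated bounds, whatever the value of $\psi(m)$.
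\end{proof}

\begin{proof}[Proof of Theorem \ref{poly-thm}]
By Proposition \ref{stab}(ii), there is an open subgroup $Z'$ of index at most $(2/\eps)^{C_\ell}$ on which $\rho\le\eps/4$. The average of $1_B$ over $Z'$ is within $\eps/4$ of $1_B$ in $L^1$. Rounding it gives a Borel set $B'\subset X/Z'$ whose preimage differs from $B$ by measure at most $\eps/2$.

Choose compact sets $L_1\subset B'$ and $L_0\subset(X/Z')\setminus B'$ of total measure greater than $1-\eps/4$. Apply Proposition \ref{disc}(ii) to $X/Z'$, with $K=Z/Z'$ and with $\delta$ smaller than the distance between $L_0$ and $L_1$. The union of the atoms $C_a$ for which $S_C+a$ meets $L_1$ differs from $A$ by measure at most $3\eps/4$.
\end{proof}

\subsection{Sets of bounded dimension}

\begin{proof}[Proof of Theorem \ref{vc-thm}(i)]
Choose a compact set $L\subset X\setminus\partial B$ with $\mu(L)>1-\eps/2$, choose $\delta$ as in the proof of Theorem \ref{main-thm}, and apply Proposition \ref{disc}(i). Each part of $X$ that meets $L$ gives a cell that is contained in $A$ or disjoint from $A$, up to a null set. If such a cell has positive measure, it is $\psi(m)$-homogeneous. All other cells have total measure less than $\eps/2$.
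\end{proof}

For part (ii) we use the inverse theorem of Jamneshan, Shalom and Tao \cite[Theorem 1.11]{jst2}: if $NG=0$ and $w\colon G\to\mathbb C$ is $1$-bounded with $\|w\|_{U^{s+1}}\ge\eta$, then $|\E\,w\,e(-P)|\ge c(s,N,\eta)>0$ for some polynomial $P\colon G\to\T$ of degree at most $s$. After subtracting $P(0)$, such a polynomial takes values in $N^{-s}\Z/\Z$. Below, all polynomials on $\G$ are internal and normalized in this way.

\begin{proof}[Proof of Theorem \ref{vc-thm}(ii)]
Let $\mathcal F_s$ be the $\sigma$-algebra generated by the polynomials of degree at most $s$ and the null sets. We first note that
\begin{equation}\label{meas}
\text{every nilspace factor of order $s$ is $\mathcal F_s$-measurable.}
\end{equation}
Indeed, let $u$ be a bounded real function of such a factor, and put $w=u-\E(u|\mathcal F_s)$. By the inverse theorem $\|w\|_{U^{s+1}}=0$. By Lemma \ref{orth}, $w$ is orthogonal to $u$, so $w=0$.

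In particular, $A$ is measurable with respect to a countable group $\mathcal P$ of polynomials of degree at most $k$. Choose $(X,\gamma)$ again, now applying Theorem \ref{cs-thm} to $1_A$ and all $e(P)$ with $P\in\mathcal P$. Each $e(P)$ is orthogonal to the bounded functions of zero $U^{k+1}$ seminorm. Hence $e(P)=f_P\circ\gamma$ for some $f_P$ of modulus one, and $1_B$ lies in the closed span of the $f_P$.

The alternating product of $f_P$ over a $(k+1)$-cube equals $1$ almost surely. By (N2), this remains true after adding $t\in Z$ at the two vertices of an edge. These two vertices are independent, so $f_P(x+t)\overline{f_P(x)}$ is almost everywhere constant in $x$. Thus
$$f_P(x+t)=e(\chi_P(t))f_P(x)$$
for some $\chi_P\in\hat Z$, and $P\mapsto\chi_P$ is a homomorphism.

Apply Proposition \ref{chang} with $\delta=\eps/8$, and let $g=\sum_{\chi\in\Gamma}B_\chi$. Then $\|1_B-g\|_2^2\le\eps/8$, and $g$ lies in the closed span of the $f_P$ with $\chi_P\in\Gamma$. These characters $\chi_P$ form a subgroup of $\Gamma$, so they are generated by some $\chi_{P_1},\dots,\chi_{P_r}$ with $r=O(D\log(2/\eps))$. If $\chi_P\in\Gamma$, then $P$ is an integer combination of $P_1,\dots,P_r$ plus a polynomial $P'$ with $\chi_{P'}=0$. The function $f_{P'}$ descends to $X/Z$, so $P'$ is $\mathcal F_{k-1}$-measurable by \eqref{meas}.

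Hence $g\circ\gamma$ is measurable with respect to $P_1,\dots,P_r$ and $\mathcal F_{k-1}$. The set $\{\operatorname{Re}g\circ\gamma\ge1/2\}$ differs from $A$ by measure at most $\eps/2$. It is within measure $\eps/4$ of a union of joint level sets of $P_1,\dots,P_r$ and finitely many polynomials of degree at most $k-1$.
\end{proof}

\section{Some examples}\label{ex-sec}

\subsection{First example: level sets of polynomials}

Let $P$ be a polynomial of degree at most $k$ on $G$. If $P$ takes the value $a$ at all but one vertex of a $(k+1)$-cube, then it takes that value at the last vertex too. So $\{P=a\}$ has no $2$-$\FOP_k$: otherwise we could compare $\sigma\equiv2$ with a function $\sigma'$ that equals $1$ at a single point and $2$ elsewhere, and obtain a cube with exactly one vertex outside the set. Together with the closure of the class of relations without $\FOP_k$ under Boolean combinations \cite{act}, this shows that finite-valued polynomials of degree $k$ must appear in Theorem \ref{main-thm}.

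\subsection{Second example: intervals}

An interval in $\Z/p\Z$ has VC-dimension at most $3$, so it has no $4$-$\FOP_2$. For prime $p$ there are no non-trivial proper subgroups, and all quadratic polynomials with values in a group of order less than $p$ are constant. The Bohr partition in Theorem \ref{main-thm} therefore cannot be replaced by cosets.

\subsection{Third example: a quadratic interval}

Let $p$ be a large prime and let $A$ be the set of $x\in\Z/p\Z$ with $x^2/p\in[0,1/2)$ modulo $1$. For fixed $b_i,b'_j$ with $i,j\in[n]$, the quantity $(a+b_i+b'_j)^2/p$ is a constant depending on $(i,j)$ plus $u_i+v_j$, for some $u,v\in[0,1)^n$ depending on $a$. So the trace of $A-a$ on this grid is determined by the position of $(u,v)$ in an arrangement of $O(n^2)$ hyperplanes in $\R^{2n}$. There are $\exp(O(n\log n))$ possible traces, and hence $\VC_2(A)=O(1)$.

On the other hand, $A$ has density $1/2+o(1)$, and by Gauss sum estimates its non-trivial Fourier coefficients are $o(1)$. So it is not close to a union of cells of any bounded Bohr partition. By the case $k=2$ of Theorem \ref{main-thm}, it has $\ell$-$\FOP_2$ for every fixed $\ell$ once $p$ is large. The natural model for $A$ has a circle as its top structure group, which bounded $\VC_2$-dimension allows and stability rules out.

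\end{document}
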